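\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\mathsf{H}}

\title{Five Queries Suffice: The Phase Transition for\\ Binary Relaxed Locally Decodable Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Relaxed Locally Decodable Code (RLDC) lets one recover any bit of an $n$-bit message from a few queries to a corrupted codeword, with the option of aborting when corruption is detected. Block et al.\ proved that binary RLDCs with two queries, perfect completeness and error below $1/2$ have exponential length. A large constant number of queries gives polynomial length, and they asked where the transition occurs.

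We show that it occurs at no more than \emph{five} queries, by constructing binary $5$-query RLDCs of polynomial length. With \emph{four} queries we obtain length $n^{O(\log\log n)}$. In the other direction, we prove that every binary $3$-query RLDC, even a nonlinear one with an adaptive decoder, contains a standard constant-query Locally Decodable Code (LDC) with $\Omega(n)$ message bits.

Hence the transition to polynomial length occurs at four or five queries, unless constant-query LDCs of polynomial length exist. The transition to length $n^{O(\log\log n)}$ occurs at exactly four, unless constant-query LDCs of that length exist.
\end{abstract}

\section{Introduction}

A Locally Decodable Code (LDC) \cite{KT00} encodes $n$ bits into $m$ bits so that each message bit can be recovered by reading a few positions, even after a constant fraction of the codeword has been corrupted. With two queries the length must be exponential \cite{KdW04}. For any larger constant number of queries, the known lower bounds are polynomial \cite{KT00,KdW04,AGKM23} and the known constructions are not. Matching vector codes \cite{Yek08,Efr12} were recently improved by Ball, Podolskii and Prior \cite{BPP26} to length $\exp(\exp(O((\log\log n)^2)))$. Whether polynomial length is possible is a central open problem.

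Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan \cite{BGHSV06} showed that polynomial length becomes possible if the decoder may give up on corrupted words.

\begin{definition}\label{def:rldc}
A code $C\colon\bits^n\to\bits^m$ is a $(q,\delta,\alpha)$-Relaxed Locally Decodable Code (RLDC) if there is a randomized decoder that receives $i\in[n]$, makes at most $q$ possibly adaptive queries to a word $y\in\bits^m$, and satisfies the following for all $x$ and $i$.
\begin{enumerate}
\item (Perfect completeness.) If $y=C(x)$, it outputs $x_i$ with probability $1$.
\item (Relaxed decoding.) If $y$ differs from $C(x)$ in at most $\delta m$ positions, it outputs $x_i$ or $\bot$ with probability at least $\alpha$.
\end{enumerate}
We say that the decoder \emph{errs} when it outputs $1-x_i$.
\end{definition}

Block, Blocki, Cheng, Grigorescu, Li, Zheng and Zhu \cite{BBC26} proved that every $(2,\delta,1/2+\varepsilon)$-RLDC has length $2^{\Omega(n)}$. They asked for the number of queries at which the length first becomes polynomial. Formally, let $q^*$ be the least $q$ such that, for some constants $\delta,\varepsilon>0$, there is a family of $(q,\delta,1/2+\varepsilon)$-RLDCs of length $n^{O(1)}$. Their theorem says that $q^*\ge3$.

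The published upper bounds are far from this. Grigorescu, Kumar, Manohar and Mon \cite{GKMM25} estimate that the construction of \cite{BGHSV06} needs at least $10^7$ queries to bring the error below $1/2$. They give a $15$-query code with error $1/3$, but its length is $n^{O(\log\log n)}$. Gur, Minzer, Weissenberg and Zheng \cite{GMWZ25} obtain nearly quadratic length with three queries over a large constant alphabet, which amounts to an unspecified constant number of bit queries.

\subsection{Our Results}

Our main result is that $q^*\le5$.

\begin{theorem}\label{thm:five}
There is a constant $\delta>0$ such that for all large $n$ there is a $(5,\delta,0.51)$-RLDC $C\colon\bits^n\to\bits^m$ with $m=n^{O(1)}$.
\end{theorem}

With one query fewer, the length is only slightly superpolynomial.

\begin{theorem}\label{thm:four}
There is a constant $\delta>0$ such that for all large $n$ there is a $(4,\delta,0.55)$-RLDC $C\colon\bits^n\to\bits^m$ with $m=n^{O(\log\log n)}$.
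\end{theorem}

Both codes are nonlinear and both decoders are adaptive. It is natural to ask whether these two features also help at three queries, where linear RLDCs are known to be LDCs \cite{GKMM25}. We show that any three-query construction would give a standard LDC of the same length.

\begin{theorem}\label{thm:three}
For all $\delta,\varepsilon>0$ there are $q',\delta',\kappa>0$ with the following property. If $C\colon\bits^n\to\bits^m$ is a $(3,\delta,1/2+\varepsilon)$-RLDC, then there is a $(q',\delta',2/3)$-LDC $C'\colon\bits^{n'}\to\bits^m$ with $n'\ge\kappa n$. Every codeword of $C'$ is a codeword of $C$.
\end{theorem}

Together with \cite{BBC26}, the three theorems give the following.

\begin{corollary}
We have $3\le q^*\le5$. Moreover, $q^*\in\{4,5\}$ unless there are constant-query LDCs of polynomial length. The least number of queries that allows length $n^{O(\log\log n)}$ is exactly $4$, unless there are constant-query LDCs of that length.
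\end{corollary}

Some hypothesis about LDCs is needed here, because a $3$-query LDC with perfect completeness is itself a $3$-query RLDC. We do not decide between $q^*=4$ and $q^*=5$.

Theorem~\ref{thm:three} follows from the next proposition. Its conclusion is false for the code of Theorem~\ref{thm:four} (Remark~\ref{rem:notldc}), so it gives an unconditional structural difference between three and four queries.

\begin{proposition}\label{prop:predict}
Let $C\colon\bits^n\to\bits^m$ be a $(3,\delta,1/2+\varepsilon)$-RLDC. There is $K=K(\delta,\varepsilon)$ such that for every $i$ some nonadaptive randomized algorithm has the following properties. It makes at most $K$ queries, it queries each position with probability at most $K/m$, and on $C(x)$ for uniformly random $x$ it outputs $x_i$ with probability at least $1/2+\varepsilon/4$.
\end{proposition}

\subsection{Technical Overview}

\paragraph{Core and Tables.}
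As in \cite{BGHSV06}, our codewords have two parts. The \emph{core} is a linear encoding of $x$. Queries to it are spread out, so they almost always return true values. The rest consists of \emph{tables}, each listing the values at $x$ of a small space of Boolean functions. The tables are so short that the adversary may rewrite all of them.

Two attacks explain why error below $1/2$ is hard to reach. In the first, the adversary writes the honest tables of another message $x'$. No test among the tables detects this, and a comparison with one core bit detects it only half the time. In the second, each table lies in its own way while agreeing with the core. Detecting this takes a comparison between tables, which costs three queries and again succeeds only half the time. The decoder must do better than $1/2$ against both attacks, and it must also produce an output.

\paragraph{Correcting the Answer Instead of Rejecting It.}
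The main idea is a test that never rejects. It first reads the values of two linear forms $\ell,\ell'$ from the core. It then asks a table for the value of the single quadratic function
\[
u\ \longmapsto\ u_i\oplus\big[\,\ell(u)\ne\ell(x)\ \text{ or }\ \ell'(u)\ne\ell'(x)\,\big],
\]
and outputs the answer. At $u=x$ this is $x_i$. At a message $x'$ with $x'_i\ne x_i$, the bracket equals $1$ with probability about $3/4$, and the answer is again $x_i$. Thus one table value makes use of two core bits, and the first attack succeeds with probability only $1/4$.

This test, which we call B, performs badly when $x'\neq x$ but $x'_i=x_i$. We therefore mix it with a test A that compares a table with one core bit, and a test C that spends all five queries on tables. In the idealized cases the error probabilities are as follows.
\begin{center}
\begin{tabular}{l|ccc|c}
Contents of the tables & A & B & C & mixture $9:3:1$\\\hline
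honest for $x'$, with $x'_i\ne x_i$ & $1/2$ & $1/4$ & $1$ & $25/52$\\
honest for $x'\ne x$, with $x'_i=x_i$ & $1/4$ & $3/4$ & $0$ & $18/52$\\
mutually inconsistent lies & $1/2$ & $1/2$ & $1/4$ & $25/52$
\end{tabular}
\end{center}
Fourier analysis reduces an arbitrary table to a random linear functional on its function space. This functional need not respect products, so it need not be evaluation at any message. We measure its failure to do so by the rank of a bilinear form, and design A so that higher rank gains the adversary nothing.

If the tables may have size $n^{O(\log\log n)}$, a single table can cover a whole line of a Reed--Muller code. Then no table can lie about $x_i$ while agreeing with the core. Comparisons between tables become unnecessary, which saves a query.

\paragraph{Two Attacks on Three Queries.}
For Theorem~\ref{thm:three}, call a position \emph{heavy} if the decoder for $x_i$ uses it often, and \emph{light} otherwise. The adversary may rewrite all heavy positions. It can copy them from an independent codeword, or it can sample each of them independently from its conditional distribution given a few light bits. We prove that, for any decision tree of depth three, the success probabilities of idealized versions of these attacks sum to at least $1$. So a decoder with error below $1/2$ can exist only if those few light bits carry information about $x_i$. This is Proposition~\ref{prop:predict}.

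\subsection{Open Questions}

\paragraph{Four or Five.}
The length in Theorem~\ref{thm:four} is superpolynomial because of the Reed--Muller code and the size of its local views. Can four queries give polynomial length?

\paragraph{Other Regimes.}
Our results concern error below $1/2$, as in \cite{BBC26}. We do not determine the threshold for error $1/3$ or for nonadaptive decoders. We also do not know whether one can take $q'=3$ in Theorem~\ref{thm:three}.

\subsection{Other Related Work}

\paragraph{From RLDCs to LDCs.}
Besides the two-query result of \cite{BBC26} and the linear three-query result of \cite{GKMM25}, Cheng, Li and Mao \cite{CLM26} show that nonadaptive $q$-query RLDCs with error below $2^{-q}$ are LDCs. Theorem~\ref{thm:three} allows nonlinearity, adaptivity and any error below $1/2$, at the price of a larger constant number of queries in the LDC. For general lower bounds on RLDCs, see \cite{GL21,GGS26}.

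\paragraph{Sources of the Techniques.}
Tables of quadratic functions go back to \cite{ALMSS98}, and our Fourier analysis follows H{\aa}stad \cite{Has01}. Hadamard tables over a repeated linear system are due to Khot \cite{Kho01}, and checks that share a query appear in \cite{ST00}. Adaptivity was used to save PCP queries in \cite{GLST98}. Combining Reed--Muller lines with Hadamard tables is the approach of \cite{GKMM25}.

The split into heavy and light positions comes from \cite{KT00}, and overwriting positions with another codeword is used in \cite{BBC26,GKMM25}. Our conditioning argument resembles correlation rounding \cite{BRS11}. Related limitations of three-query proofs of proximity appear in \cite{BHLM09}. The passage from average-case to worst-case decoding is due to Bri\"et, Dvir and Gopi \cite{BDG19}.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and identify $\bits$ with $\F_2$. Bits and Boolean functions are added and multiplied over $\F_2$, so $f^2=f$ for every Boolean function $f$. We write $X_i$ for the $i$-th coordinate function on $\F_2^n$, $\Ent$ for Shannon entropy, and $\Ent_2$ for the binary entropy function.

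\begin{definition}
A code $C\colon\bits^n\to\bits^m$ is a $(q,\delta,\alpha)$-LDC if there is a randomized $q$-query decoder that outputs $x_i$ with probability at least $\alpha$, for all $x$, all $i$, and every word that differs from $C(x)$ in at most $\delta m$ positions.
\end{definition}

Theorem~\ref{thm:five} uses the following two results.

\begin{theorem}[Goldreich, Gur and Komargodski \cite{GGK19}]\label{thm:base}
There are constants $q$ and $\delta_0>0$ such that for all large $n$ there is an $\F_2$-linear $(q,\delta_0,2/3)$-RLDC $B\colon\F_2^n\to\F_2^N$ with $N=n^{O(1)}$.
\end{theorem}

\begin{theorem}[Raz \cite{Raz98}]\label{thm:raz}
For all $\gamma,\eta>0$ and $a\in\mathbb N$ there is $t$ with the following property. If a two-player one-round game has value at most $1-\gamma$ and answer sets of size at most $a$, then its $t$-fold parallel repetition has value at most $\eta$.
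\end{theorem}

We also use the Sauer--Shelah lemma: a subset of $\bits^n$ with more than $\sum_{j\le d}\binom nj$ elements projects onto all of $\bits^I$ for some $I\subseteq[n]$ with $|I|>d$.

\section{Constructions with Four and Five Queries}

Both constructions use the same tests. We analyze the tests first, and then instantiate them.

\subsection{Tables and Tests}

Let $\cF$ be a linear space of Boolean functions on $\F_2^n$ that contains the constant $1$. The \emph{table} of $\cF$ for the message $x$ lists $f(x)$ for all $f\in\cF$ with $f(0)=0$. We extend any received table $h$ to all of $\cF$ by the rule $h(f+1)=h(f)+1$. Each value $h(f)$ costs one query, and an uncorrupted table has $h(f)=f(x)$ for all $f\in\cF$.

For a linear functional $\lambda\colon\cF\to\F_2$, let
\[
\widehat h(\lambda)=\E_{f\in\cF}\,(-1)^{h(f)+\lambda(f)}.
\]
By Parseval's identity, the numbers $\widehat h(\lambda)^2$ form a probability distribution. By the extension rule, it is supported on functionals with $\lambda(1)=1$.

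\begin{definition}\label{def:system}
A \emph{table system} consists of the following.
\begin{enumerate}
\item A list of linear forms on $\F_2^n$, called the \emph{core}.
\item For each $i\in[n]$, a distribution over pairs $(U,L)$. Here $U$ names a space $\cF_U$ of Boolean functions, and $L$ describes a space of linear forms. The space $\cF_U$ contains $1$, $X_i$, and $\ell\ell'$ for all $\ell,\ell'\in L$. In particular it contains $L$.
\item A randomized rule that, given $(U,L)$, picks a core position whose form is uniform in $L$.
\end{enumerate}
The system is \emph{$K$-smooth} if, for each $i$ and random $(U,L)$, the rule picks every core position with at most $K$ times the uniform probability. It is \emph{linked} if each $U$ also comes with a distribution over names $V$ of spaces with $1\in\cF_V\subseteq\cF_U$.
\end{definition}

The code of a table system consists of one table for each name $U$ or $V$, followed by copies of the core evaluated at $x$. We use the least number of copies for which the tables fill at most a $1/n$ fraction of the codeword. If the tables and one copy of the core have total size $S$, then the code has length at most $nS$. Each core query goes to a uniformly random copy.

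On input $i$, the decoder draws $(U,L)$ and a uniform $a\in\cF_U$, and reads $h_U(a)$. It can then evaluate a function $f\in\cF_U$ in two ways.
\begin{itemize}
\item A \emph{plain probe} of $f$ returns $h_U(a)+h_U(a+f)$. It costs one further query.
\item A \emph{linked probe} of $f$ draws a fresh $V$ and a fresh uniform $c\in\cF_V$, and returns $h_U(a)+h_U(a+f+c)+h_V(c)$. It costs two further queries.
\end{itemize}
In a system without links, every linked probe is replaced by a plain probe. The decoder runs one of three tests.

\begin{description}
\item[Test A.] Pick a uniform $\ell\in L$, read its value $\beta$ from the core, and set $\varphi=\ell+\beta$. Without making a query, pick a uniform $\psi\in L+\{0,1\}$. Make a linked probe of $\varphi\psi$, and output $\bot$ if it returns $1$. Otherwise output a plain probe of $X_i+\varphi$.
\item[Test B.] Pick independent uniform $\ell,\ell'\in L$, read their values $\beta,\beta'$ from the core, and set $\varphi=\ell+\beta$ and $\varphi'=\ell'+\beta'$. Output a linked probe of $X_i+\varphi+\varphi'+\varphi\varphi'$.
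\item[Test C.] Make a linked probe of the zero function, and output $\bot$ if it returns $1$. Otherwise output a linked probe of $X_i$.
\end{description}

Counting the query $h_U(a)$, each test makes at most five queries. Without links, Tests A and B make at most four. On an uncorrupted codeword every probe of $f$ returns $f(x)$, and $\varphi(x)=\varphi'(x)=0$. So all three tests have perfect completeness.

For the next two claims, fix $x$, $i$ and arbitrary tables, and assume that the core is uncorrupted. For a functional $\lambda$ on $\cF_U$, define
\[
\theta=\theta(U,\lambda)=\E_{V\mid U}\ \widehat{h_V}\big(\lambda|_{\cF_V}\big)\in[-1,1].
\]
In a system without links, set $\theta=1$.

\begin{claim}\label{clm:sample}
The output distribution of each test is unchanged by the following replacement. After drawing $(U,L)$, draw $\lambda$ with probability $\widehat{h_U}(\lambda)^2$. Answer a plain probe of $f$ with $\lambda(f)$. Answer a linked probe of $f$ with $\lambda(f)+\xi$, where $\xi$ is a fresh random bit with $\E(-1)^\xi=\theta$.
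\end{claim}

\begin{proof}
Condition on $(U,L)$ and on the functions to be probed, which do not depend on $a$ or on the coins of the probes. We may assume that Tests A and C always make both probes. For all $g,g'\in\cF_U$,
\[
\E_a(-1)^{h_U(a+g)+h_U(a+g')}=\sum_\lambda\widehat{h_U}(\lambda)^2(-1)^{\lambda(g+g')}.
\]
Also $\E_{V,c}(-1)^{\lambda(c)+h_V(c)}=\theta$. Let $b$ be the result of one probe, or the sum of the results of two. In the latter case $h_U(a)$ cancels, so in both cases $b$ contains exactly two terms from $h_U$. Hence
\[
\E(-1)^b=\sum_\lambda\widehat{h_U}(\lambda)^2(-1)^{\lambda(f)}\,\theta(U,\lambda)^k,
\]
where $f$ is the sum of the functions involved and $k$ is the number of linked probes involved. The replacement gives the same expectations, and these determine the joint distribution of at most two bits.
\end{proof}

We now fix $(U,L,\lambda)$. Let $Z=\{\ell+\ell(x):\ell\in L\}$. This is a linear space, and $\varphi,\varphi'$ are uniform in it. We use three parameters:
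\begin{itemize}
\item $w=\lambda(X_i)+x_i\in\bits$, which records whether $\lambda$ claims the wrong message bit;
\item $d\in\bits$, which is $1$ if $\lambda$ is nonzero on $Z$, that is, if $\lambda(\ell)\ne\ell(x)$ for some $\ell\in L$;
\item the rank $r$ of the symmetric bilinear form $\Lambda(\varphi,\varphi')=\lambda(\varphi\varphi')$ on $Z$.
\end{itemize}
Since $\Lambda(\varphi,\varphi)=\lambda(\varphi)$, the condition $d=1$ implies $r\ge1$. We call $(U,L,\lambda)$ \emph{deceptive} if $w=1$ and $d=0$.

\begin{claim}\label{clm:errors}
Conditioned on $(U,L,\lambda)$, the three tests err with probabilities
\[
e_A=w\,\theta\,2^{-r-1}+\begin{cases}1/4&\text{if }d=1,\\ w/2&\text{if }d=0,\end{cases}
\qquad
e_B=\frac{1-(-1)^w\theta\zeta}{2},
\qquad
e_C=\frac{(1+\theta)(1-(-1)^w\theta)}{4}.
\]
Here $|\zeta|\le2^{-r}$, and $\zeta=-1/2$ if $r=1$.
\end{claim}

\begin{proof}
In Test A, $\psi$ is uniform in $Z+\{0,1\}$. Suppose that $\varphi$ is in the kernel of $\Lambda$, which has probability $2^{-r}$. Then $\lambda(\varphi)=\Lambda(\varphi,\varphi)=0$, so $\lambda(\varphi\psi)=0$ for every $\psi$. The linked probe therefore returns $0$ with probability $(1+\theta)/2$. For any other $\varphi$, the map $\psi\mapsto\lambda(\varphi\psi)$ is linear and nonzero, and this probability is $1/2$. The plain probe gives the wrong bit exactly when $w+\lambda(\varphi)=1$ in $\F_2$. Thus
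\[
e_A=\tfrac12\Pr[w+\lambda(\varphi)=1]+w\cdot2^{-r}\cdot\theta/2,
\]
which is the stated formula.

In Test B, the output plus $x_i$ equals $w+\lambda(\varphi)+\lambda(\varphi')+\Lambda(\varphi,\varphi')+\xi$. This gives the formula for $e_B$, with
\[
\zeta=\E_{\varphi,\varphi'}(-1)^{\lambda(\varphi)+\lambda(\varphi')+\Lambda(\varphi,\varphi')}
=\E_\varphi\Big[(-1)^{\lambda(\varphi)}\,\one\big[\Lambda(\varphi,\cdot)=\lambda|_Z\big]\Big].
\]
The indicator is supported on at most one coset of the kernel, so $|\zeta|\le2^{-r}$. If $r=1$, symmetry gives $\Lambda(\varphi,\varphi')=\mu(\varphi)\mu(\varphi')$ for a nonzero functional $\mu$, and the diagonal gives $\mu=\lambda|_Z$. The indicator then says that $\lambda(\varphi)=1$, so $\zeta=-1/2$.

The formula for $e_C$ follows from the independence of the two noise bits.
\end{proof}

The next lemma reduces soundness to a statement about deceptive triples.

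\begin{lemma}\label{lem:system}
Consider the code of a $K$-smooth table system with $n\ge2$, and a received word within relative distance $\delta$ of the encoding of $x$. Draw $(U,L,\lambda)$ as in Claim~\ref{clm:sample}.
\begin{enumerate}
\item Without links, running Tests A and B with probabilities $\frac34,\frac14$ gives error at most
\[\tfrac7{16}+\Pr[\text{deceptive}]+4K\delta.\]
\item With links, running Tests A, B and C with probabilities $\frac9{13},\frac3{13},\frac1{13}$ gives error at most
\[\tfrac{25}{52}+\E\big[\,|\theta|\cdot\one[\text{deceptive}]\,\big]+4K\delta.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The copies of the core fill at least half of the codeword, so at most a $2\delta$ fraction of their positions are corrupted. Each test makes at most two core queries, at locations that do not depend on any answers. At a cost of $4K\delta$ we may therefore assume that the core is uncorrupted. Let $e$ be the error conditioned on $(U,L,\lambda)$.

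In the first setting, $\theta=1$ and $16e=12e_A+4e_B$. In the second, $52e=36e_A+12e_B+4e_C$. Claim~\ref{clm:errors} gives the following upper bounds, written term by term.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|l}
Case & $16e$, without links & $52e$, with links\\\hline
$w=0,\ d=0$ & $0+4$ & $0+12+1$\\
$w=0,\ d=1$ & $3+3$ & $9+9+1$\\
$w=1,\ d=1,\ r=1$ & $6+1$ & $(9+9\theta)+(6-3\theta)+(1+\theta)^2$\\
$w=1,\ d=1,\ r\ge2$ & $\frac92+\frac52$ & $\frac{27}2+\frac{15}2+4$\\
$w=1,\ d=0$ & $12+4$ & $(18+18|\theta|)+(6+6|\theta|)+(1+3|\theta|)$
\end{tabular}
\end{center}
In the first four rows the totals are at most $7$ and $25$, respectively. The last row is the deceptive case, with totals $16$ and $25+27|\theta|$. Averaging proves both statements.
\end{proof}

In both constructions we use the following observation. The restriction of $\lambda$ to the linear forms in $\cF_U$ extends to a functional on all linear forms on $\F_2^n$, and such a functional is evaluation at a point. So there is $e\in\F_2^n$, depending only on $x$, $U$ and $\lambda$, with
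\begin{equation}\label{eq:point}
\lambda(\ell)+\ell(x)=\ell(e)\qquad\text{for every linear form }\ell\in\cF_U.
\end{equation}
The triple $(U,L,\lambda)$ is deceptive exactly when $e_i=1$ and every form in $L$ vanishes at $e$.

\subsection{Warm-up: Four Queries}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Let $D=\lceil\log_2n\rceil$, and identify the indices $i\in[n]$ with distinct points $p_i\in\bits^D$. Let $\F$ be the smallest field of characteristic two with $|\F|-1\ge200D$, and let $M=\log_2|\F|$. Let $P_x$ be the multilinear polynomial in $D$ variables that equals $x_i$ at each $p_i$ and vanishes on the rest of $\bits^D$. The map $x\mapsto P_x$ is $\F_2$-linear.

Choose $\F_2$-linear maps $g_1,\dots,g_M\colon\F\to\F_2^{400}$ such that every nonzero element of $\F$ is sent to zero by fewer than $M/200$ of them. Random maps fail on a given element with probability at most $2^M\cdot2^{-400M/200}=2^{-M}$. There are $2^M-1$ nonzero elements, so suitable maps exist.

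\emph{The system.} The core consists of the forms
\[
x\mapsto\langle\gamma,g_j(P_x(z))\rangle,\qquad(z,j,\gamma)\in\F^D\times[M]\times\F_2^{400}.
\]
Let $U=(i,v)$ for a uniform $v\in\F^D$. For $t\in\F\setminus\{0\}$ and $j\in[M]$, let $L_{t,j}$ be the space of core forms with $z=p_i+tv$ and this value of $j$. Let $\cF_U$ be spanned by $1$, $X_i$, and all products of two forms that lie in the same $L_{t,j}$. Finally, let $L=L_{t,j}$ for uniform $t$ and $j$.

Choosing a uniform $\gamma$ picks a uniform form in $L$. The position $(p_i+tv,j,\gamma)$ is uniform in the core, so the system is $1$-smooth. We have $\dim\cF_U\le2+400^2|\F|M=O(D\log D)$, and there are $n|\F|^D$ tables. The code therefore has length $2^{O(D\log D)}=n^{O(\log\log n)}$.

\emph{Soundness.} Fix $U$ and $\lambda$, and let $e$ be as in \eqref{eq:point}. The pair $(t,j)$ is still uniform. A deceptive triple requires $e_i=1$ and $g_j(P_e(p_i+tv))=0$. If $e_i=1$, the polynomial $t\mapsto P_e(p_i+tv)$ has degree at most $D$ and is nonzero at $t=0$. Hence
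\[
\Pr[\text{deceptive}]\le\frac D{|\F|-1}+\frac1{200}\le0.01.
\]
With $\delta=1/1600$, Lemma~\ref{lem:system} bounds the error by $0.4375+0.01+0.0025=0.45$.
\end{proof}

\begin{remark}\label{rem:notldc}
For large $n=2^D$, this code violates the conclusion of Proposition~\ref{prop:predict}. The tables, together with the core positions whose point $z$ agrees with $p_i$ in at least $D/2$ coordinates, form at most a $1/n+2/|\F|$ fraction of the codeword. For constant $K$, the algorithm avoids them with probability $1-o(1)$.

Take any $K\le D/(2M)$ of the remaining points. Assign to them disjoint sets of $M$ coordinates on which they differ from $p_i$. For one such point $z$, let $u_1,\dots,u_M\in\F\setminus\{0\}$ be the assigned coordinates of $z+p_i$. Let $Y_k$ be the $\F_2$-span of all subproducts of $u_1,\dots,u_k$, including $1$. As $\F$ has dimension $M$, we have $Y_k=Y_{k-1}$ for some $k\le M$. Then $u_kY_{k-1}=Y_{k-1}$, so $1+u_kG(u_1,\dots,u_{k-1})=0$ for some multilinear $G$ over $\F_2$. This gives a polynomial in the assigned variables that vanishes at $z$ and equals $1$ at $p_i$.

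The product of these $K$ polynomials is $P_e$ for some $e$ with $e_i=1$. Adding $e$ to the message flips $x_i$ and preserves all $K$ answers. So the algorithm succeeds with probability at most $1/2+o(1)$.
\end{remark}

\subsection{Five Queries and Polynomial Length}

We start from the linear code $B$ of Theorem~\ref{thm:base}, and write $B_j$ for the linear form at position $j$. By reading its entire decision tree and increasing the constant $q$, we may assume that its decoder is nonadaptive. On input $i$ it then queries a random tuple $Q=(j_1,\dots,j_q)$ of distinct positions.

Fix $i$. Call $j$ \emph{heavy} if $\Pr[j\in Q]>q/(\delta_0N)$, and \emph{light} otherwise. There are at most $\delta_0N$ heavy positions. Call $z\in\F_2^q$ \emph{misleading} for $Q$ if $z=B(e)_Q$ for some $e$ with $e_i=1$.

Consider the following game $\mathcal G_i$. The referee draws $Q$ and independent uniform $s,s'\in[q]$. The first player receives $(Q,s)$ and answers with $z\in\F_2^q$. The second player receives $j_{s'}$ and answers with a bit. They win if all of the following hold:
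\begin{enumerate}
\item $z$ is misleading for $Q$;
\item $z_s=0$ in case $j_s$ is light;
\item the second player's answer equals $z_{s'}$.
\end{enumerate}

\begin{claim}\label{clm:game}
The game $\mathcal G_i$ has value at most $1-2/(3q^2)$.
\end{claim}

\begin{proof}
Fix deterministic strategies, and view the second player's strategy as a word $y\in\F_2^N$. Obtain $y'$ by setting the light positions of $y$ to zero. Then $y'$ is within distance $\delta_0N$ of $B(0)=0$. By perfect completeness, the decoder of $B$ outputs $1$ whenever it sees a misleading view. So with probability at least $2/3$, the view $y'_Q$ is not misleading. Fix such a $Q$.

If $y_Q\ne y'_Q$, some light position $j_k$ has $y_{j_k}=1$, and the players lose when $s=s'=k$. Otherwise $y_Q$ is not misleading, so every misleading answer differs from $y_Q$ in some coordinate. In either case the players lose on at least one of the $q^2$ pairs $(s,s')$.
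\end{proof}

By Theorem~\ref{thm:raz}, there is a constant $t$ such that the $t$-fold repetition of every $\mathcal G_i$ has value at most $\eta=10^{-5}$.

\begin{proof}[Proof of Theorem~\ref{thm:five}]
\emph{The system.} Let $U$ consist of $i$ and the first player's questions $(Q^1,s^1),\dots,(Q^t,s^t)$ in the repeated game. Let $V$ consist of $i$ and the second player's questions, drawn from their conditional distribution given $U$. Call entry $s^k$ of $Q^k$ the $k$-th \emph{selected} position. Define the spaces as follows.
\begin{itemize}
\item $L$ is spanned by the forms $B_j$ at the selected positions that are light.
\item $\cF_U$ is spanned by $1$, $X_i$, all $B_j$ with $j$ in some $Q^k$, and all products of two forms in $L$.
\item $\cF_V$ is spanned by $1$ and the forms $B_j$ at the second player's questions.
\end{itemize}
Then $\cF_V\subseteq\cF_U$. There are at most $n(qN^q)^t+nN^t$ tables, each of constant size.

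Set $B_j=0$ for $N<j\le2N$. The core lists the form $B_{u_1}+\dots+B_{u_t}$ for every $(u_1,\dots,u_t)\in[2N]^t$. The code therefore has length $n^{O(1)}$.

To pick a form in $L$, toss a fair coin for each $k\in[t]$. If it lands heads and the $k$-th selected position is light, let $u_k$ be that position. Otherwise choose $u_k$ uniformly from $\{N+1,\dots,2N\}$. The resulting form is the sum of a random subset of the generators of $L$, so it is uniform in $L$. Over a random $U$, the indices $u_1,\dots,u_t$ are independent, and each takes any given value with probability at most $q/(\delta_0N)$. Thus the system is $K$-smooth for the constant $K=(2q/\delta_0)^t$.

\emph{Soundness.} Fix $x$, $i$ and arbitrary tables. We turn them into a strategy for the repeated game. The first player draws $\lambda$ with probability $\widehat{h_U}(\lambda)^2$ and answers $\lambda(B_j)+B_j(x)$ for each position $j$ in each $Q^k$. The second player draws $\mu$ with probability $\widehat{h_V}(\mu)^2$ and answers $\mu(B_j)+B_j(x)$ to each question $j$.

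Suppose that $(U,L,\lambda)$ is deceptive and $\mu=\lambda|_{\cF_V}$. By \eqref{eq:point}, the first player's answers are restrictions of a codeword $B(e)$ with $e_i=1$ that vanishes at all selected light positions. The second player agrees with these answers. So the players win all $t$ games, and therefore
\[
\E_{U,V}\sum_{\lambda\text{ deceptive}}\widehat{h_U}(\lambda)^2\,\widehat{h_V}\big(\lambda|_{\cF_V}\big)^2\le\eta.
\]
The triangle inequality and Cauchy--Schwarz now give $\E\big[|\theta|\cdot\one[\text{deceptive}]\big]\le\sqrt\eta<0.004$. With $\delta=1/(1000K)$, Lemma~\ref{lem:system} bounds the error by $25/52+0.004+0.004<0.49$.
\end{proof}

\section{Three-Query RLDCs Contain LDCs}

We prove Theorem~\ref{thm:three} in three steps. The first is an inequality about a single decision tree. The second applies it to a relaxed decoder and proves Proposition~\ref{prop:predict}. The third passes from random messages to all messages of a subcode.

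\subsection{An Inequality for Decision Trees of Depth Three}

In this subsection, each position is labelled heavy or light, and each leaf of a decision tree accepts or rejects.

\begin{lemma}\label{lem:tree}
Let $T$ be a decision tree of depth at most $3$, and let $c$ be a random binary string that $T$ accepts with probability $1$. Let $\omega$ be a random variable that determines all light bits of $c$ appearing in $T$. Consider two ways of replacing the heavy bits of $c$.
\begin{enumerate}
\item Copy them from an independent copy of $c$. Let $A$ be the probability that $T$ accepts the result.
\item Given $\omega$, set each heavy bit $v$ to $1$ independently with probability $\Pr[c_v=1\mid\omega]$. Let $R$ be the probability that $T$ accepts the result.
\end{enumerate}
Then $A+R\ge1$.
\end{lemma}

We may assume that no path repeats a position, and that no query leads to two leaves with the same label. For a subtree $S$, substituting the light bits gives a predicate $S_\omega$ of the heavy bits. A \emph{literal} is a heavy bit or its negation.

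\begin{claim}\label{clm:types}
Every subtree $S$ of depth at most $2$ has one of the following types.
\begin{enumerate}
\item[(I)] $S_\omega$ is always a constant or one of two fixed literals.
\item[(II)] $S_\omega$ is always $y\wedge y'$ or $\neg y\vee y'$, for fixed literals $y,y'$ on different positions.
\item[(III)] $S_\omega$ does not depend on $\omega$.
\end{enumerate}
\end{claim}

\begin{proof}
A leaf has type (I). If the root is light, each of its two children yields a constant or one fixed literal. If the root is heavy and neither child is a heavy query, then $S_\omega$ depends only on the root bit. Both cases have type (I). Otherwise the root is heavy and one branch contributes a conjunction $y\wedge y'$. If the other child is a light query, we get type (II). If not, $S$ has no light query and we get type (III).
\end{proof}

Let $\rho(\omega)$ be the probability that $S_\omega$ holds under the second replacement rule.

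\begin{claim}\label{clm:round}
Suppose that, given $\omega$, the string $c$ satisfies $S_\omega$ with probability at least $p$, where $S$ has depth at most $2$. Then $\rho(\omega)\ge p^2/2$. Moreover, $\rho(\omega)\ge p$ if $S_\omega$ is a literal, $\rho(\omega)\ge p^2$ if it is a conjunction of two literals, and $\rho(\omega)\ge3p/4$ if it is a disjunction of two literals.
\end{claim}

\begin{proof}
The rule preserves the conditional probability of each literal. This gives the bounds for literals and conjunctions. In a disjunction, the probabilities of the two literals sum to at least $p$, so $\rho\ge1-(1-p/2)^2\ge3p/4$. In general, $S_\omega$ is a disjoint union of at most two conjunctions of at most two literals each. If $c$ satisfies these with probabilities $p_0$ and $p_1$, then $\rho\ge p_0^2+p_1^2\ge p^2/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
The statement is trivial if $T$ is a leaf. Otherwise we distinguish two cases.

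\medskip\noindent\emph{The root is light.}
Partition the probability space into classes according to the root bit and the predicate $S_\omega$ of the subtree that it selects. On each class, $c$ satisfies the predicate with probability $1$. If a class has probability $s$, an independent copy of $c$ satisfies its predicate with probability at least $s$. So the class contributes at least $s^2$ to $A$.

By Claim~\ref{clm:round} with $p=1$, it contributes at least $(1-b)s$ to $R$. Here $b=1/2$ for type (III), $b=1/4$ for the disjunction of type (II), and $b=0$ otherwise. Now
\[
s^2+(1-b)s\ \ge\ \tfrac32s-\tfrac14\big(\tfrac12+b\big)^2.
\]
We sum the subtracted terms over the classes of positive probability that belong to one subtree. A subtree of type (I) has at most three such classes, since the constant $0$ cannot occur, and so the sum is at most $3/16$. It is at most $1/16+9/64$ for type (II), and at most $1/4$ for type (III). There are two subtrees, so $A+R\ge\frac32-2\cdot\frac14=1$.

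\medskip\noindent\emph{The root is a heavy position $v$.}
Fix $b\in\bits$, let $S$ be the subtree for the answer $b$, and put $p=p(\omega)=\Pr[c_v=b\mid\omega]$. Let $A_b$ and $R_b$ be the probabilities of accepting through this branch under the two rules. It suffices to prove
\begin{equation}\label{eq:branch}
\Delta:=A_b+R_b-\tfrac32\,\E p\ \ge\ -\tfrac14,
\end{equation}
because summing over $b$ then gives $A+R\ge\frac32-\frac12$.

Whenever $c_v=b$, the string $c$ satisfies $S_\omega$. So Claim~\ref{clm:round} applies with this $p$. As $v$ does not occur in $S$, we have $R_b=\E[p\rho]$.

Let $\omega'$ be an independent copy of $\omega$, and let $\sigma(\omega)$ be the probability that $S_\omega$ logically implies $S_{\omega'}$. Under the first rule, the branch accepts whenever the copy supplying the heavy bits has $c_v=b$ and its predicate implies the predicate of the copy supplying the light bits. Thus $A_b\ge\E[p\sigma]$, and
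\[
\Delta\ge\E[J],\qquad\text{where }J=p\rho+p\sigma-\tfrac32p.
\]
We bound $\E[J]$ for each type.

\smallskip\noindent\emph{Type (III).} Here $\sigma=1$, so $J\ge-p(1-p^2)/2\ge-p(1-p)\ge-1/4$.

\smallskip\noindent\emph{Type (II).} Let $s$ be the probability of the disjunction. The conjunction implies the disjunction, so on the conjunction $\sigma=1$ and
\[
J\ge p^3-\frac p2\ge-\frac1{3\sqrt6}>-\frac9{64}.
\]
On the disjunction $\sigma\ge s$, so $J\ge\frac34p^2-(\frac32-s)p\ge-\frac13(\frac32-s)^2$. Hence
\[
-\Delta\le\frac9{64}(1-s)+\frac s3\Big(\frac32-s\Big)^2
=\frac{63}{256}-\frac13\Big(s-\frac38\Big)^2\Big(\frac94-s\Big)<\frac14.
\]

\smallskip\noindent\emph{Type (I).} Let $s$ be the probability of the constant $1$. On the constant $0$ we have $p=0$ and $J=0$. On the constant $1$ we have $J=p(s-\frac12)\ge-\max(0,\frac12-s)$. On a literal of probability $s'$ we have $\sigma\ge s+s'$, so
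\[
J\ge p^2-\big(\tfrac32-s-s'\big)p\ge-\tfrac14\big(\tfrac32-s-s'\big)^2.
\]
By the AM--GM inequality, $\frac{s'}4(\frac32-s-s')^2\le\frac1{27}(\frac32-s)^3=\frac18(1-\frac{2s}3)^3$. There are at most two literals, so
\[
-\Delta\le\tfrac14\big(1-\tfrac{2s}3\big)^3+s\max\big(0,\tfrac12-s\big).
\]
For $s\ge1/2$ this is at most $1/4$. For $s\le1/2$ it equals $\frac14-\frac23s^2-\frac2{27}s^3\le\frac14$. This proves \eqref{eq:branch}.
\end{proof}

\subsection{From a Relaxed Decoder to a Predictor}

The second rule of Lemma~\ref{lem:tree} conditions on the light bits of one particular tree. An adversary must fix each heavy bit before the tree is drawn. We handle this by giving each heavy position a random set of light positions in advance, and enlarging these sets until the particular tree adds little information.

\begin{proof}[Proof of Proposition~\ref{prop:predict}]
Fix $i$. View the decoder as a random decision tree $T$ of depth at most $3$, which \emph{accepts} when it outputs $1$. Each tree contains at most $7$ positions. Let $\pi_j$ be the probability that $j$ appears in $T$. Call $j$ heavy if $\pi_j>7/(\delta m)$, and light otherwise. There are at most $\delta m$ heavy positions. Write $H(T)$ and $L(T)$ for the sets of heavy and light positions in $T$.

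Let $\nu_b$ be the distribution of $C(x)$ for uniform $x$ with $x_i=b$. By perfect completeness, every tree of positive probability accepts every string in the support of $\nu_1$. For a set $W$ of positions, write $p_v(W)=\Pr_{\nu_1}[c_v=1\mid c_W]$. This is a function of $c_W$, and we set it to $1/2$ on patterns that are impossible under $\nu_1$.

\medskip\noindent\emph{The sets.}
We define random sets $N_r(v)$ of light positions, for heavy $v$ and $r\ge0$. Start with $N_0(v)=\emptyset$. Draw the sets $N_r(u)$ independently of each other and of $T$, and put
\[
W_r=L(T)\cup\bigcup_{u\in H(T)}N_r(u).
\]
Let $N_{r+1}(v)$ have the distribution of $W_r$ conditioned on $v\in H(T)$. By induction, $|W_r|\le7\cdot8^r$. For a light position $j$,
\[
\Pr[j\in W_{r+1}]\le\pi_j+\sum_{v\text{ heavy}}\pi_v\Pr[j\in W_r\mid v\in H(T)]\le\pi_j+7\Pr[j\in W_r].
\]
Hence $\Pr[j\in W_r]\le7\cdot8^r/(\delta m)$.

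\medskip\noindent\emph{Choosing $r$.}
With $c\sim\nu_1$ independent of the trees and sets, let
\[
\Phi_r=\sum_{v\text{ heavy}}\pi_v\,\E\big[p_v(N_r(v))^2\big]\in[0,7].
\]
For $v\in H(T)$ we have $N_r(v)\subseteq W_r$. Orthogonality of conditional expectations and the definition of $N_{r+1}$ give
\[
\E\sum_{v\in H(T)}\big(p_v(W_r)-p_v(N_r(v))\big)^2=\Phi_{r+1}-\Phi_r.
\]
For some $r<\lceil49/\varepsilon^2\rceil$, this is at most $\varepsilon^2/7$. Fix such an $r$. By Cauchy--Schwarz,
\begin{equation}\label{eq:close}
\E\sum_{v\in H(T)}\big|p_v(W_r)-p_v(N_r(v))\big|\le\varepsilon.
\end{equation}

\medskip\noindent\emph{The attack.}
Given a codeword $c$, the adversary draws all the sets $N_r(v)$ and tosses a fair coin. On heads, it copies the heavy bits from an independent sample of $\nu_1$. On tails, it sets each heavy bit $v$ to $1$ independently with probability $p_v(N_r(v))$. This changes at most $\delta m$ positions and does not depend on $T$.

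Let $g$ be the probability that $T$ accepts the resulting word, conditioned on $T$, the sets and $c$. It depends on $c$ only through $c_{W_r}$. If $c\sim\nu_0$, acceptance is an error, so relaxed decoding gives
\[
\E_{\nu_0}[g]\le\tfrac12-\varepsilon.
\]
Now let $c\sim\nu_1$. For fixed $T$ and fixed sets, apply Lemma~\ref{lem:tree} with $\omega=c_{W_r}$. Heads gives exactly the first rule. Tails differs from the second rule only in using $p_v(N_r(v))$ in place of $p_v(W_r)$. Coupling the heavy bits one at a time, \eqref{eq:close} shows that this changes the average acceptance probability by at most $\varepsilon$. Therefore
\[
\E_{\nu_1}[g]\ge\tfrac12-\tfrac\varepsilon2.
\]

\medskip\noindent\emph{The predictor.}
Draw $T$ and the sets, read $c_{W_r}$, and output $1$ with probability $g$. On a uniformly random message, this is correct with probability
\[
\tfrac12+\tfrac12\big(\E_{\nu_1}[g]-\E_{\nu_0}[g]\big)\ge\tfrac12+\tfrac\varepsilon4.
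\]
The two bounds on its queries hold with $K=7\cdot8^{\lceil49/\varepsilon^2\rceil}/\delta$.
\end{proof}

\subsection{From Predictors to an LDC}

The last step is a form of the average-case to worst-case reduction of Bri\"et, Dvir and Gopi \cite{BDG19}. We include a direct proof.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $f_i(x)$ be the probability that the $i$-th predictor of Proposition~\ref{prop:predict} outputs $1$ on $C(x)$. Draw a uniform message $x$ and independent uniform thresholds $\tau_1,\dots,\tau_n\in[0,1]$. Put $s_i=\one[f_i(x)>\tau_i]$. Then $\Pr[s_i=x_i]\ge1/2+\varepsilon/4$ for each $i$. Since $s$ is determined by $x$ and $\tau$, Fano's inequality gives
\[
\Ent(s\mid\tau)=n-\Ent(x\mid s,\tau)\ge\beta n,\qquad\text{where }\beta=1-\Ent_2(1/2-\varepsilon/4)>0.
\]

Choose $\gamma\in(0,1/4)$ with $\Ent_2(2\gamma)+2\gamma\le\beta/2$, and let $Z=\{i:|f_i(x)-\tau_i|\le\gamma\}$. Each index lies in $Z$ with probability at most $2\gamma$. So $\Ent(Z,s_Z)\le\beta n/2$, and hence $\Ent(s\mid\tau,Z,s_Z)\ge\beta n/2$. We can therefore fix $\tau$ and a set $Z$ such that the messages giving rise to this $Z$ produce at least $2^{\beta n/2}$ different patterns $s_{[n]\setminus Z}$.

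Choose $\kappa\in(0,1/2)$ with $\Ent_2(\kappa)<\beta/2$. Since $\sum_{j\le\kappa n}\binom nj\le2^{\Ent_2(\kappa)n}$, the Sauer--Shelah lemma gives a set $I\subseteq[n]\setminus Z$ with $|I|>\kappa n$ on which all patterns occur. Thus for each $z\in\bits^I$ there is a message $x(z)$ such that, for all $i\in I$,
\[
f_i(x(z))>\tau_i+\gamma\ \text{ if }z_i=1,\qquad f_i(x(z))<\tau_i-\gamma\ \text{ if }z_i=0.
\]

Define $C'(z)=C(x(z))$ and $\delta'=\gamma/(2K)$. Corrupting at most $\delta'm$ positions changes the probability that a predictor outputs $1$ by at most $\gamma/2$. To decode $z_i$, run the $i$-th predictor $O(1/\gamma^2)$ times and compare the fraction of ones with $\tau_i$. By Hoeffding's inequality, the result is correct with probability at least $2/3$. The number of queries is $q'=O(K/\gamma^2)$, which depends only on $\delta$ and $\varepsilon$.
\end{proof}

\begin{thebibliography}{BGHSV06}
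\small

\bibitem[AGKM23]{AGKM23} O.~Alrabiah, V.~Guruswami, P.~Kothari and P.~Manohar. A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation. \emph{STOC}, 2023.

\bibitem[ALMSS98]{ALMSS98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J.~ACM}, 1998.

\bibitem[BPP26]{BPP26} M.~Ball, V.~Podolskii and M.~Prior. Quasipolynomial-size private simultaneous messages, improved PIR and LDC. arXiv:2612.15483, 2026.

\bibitem[BRS11]{BRS11} B.~Barak, P.~Raghavendra and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. \emph{FOCS}, 2011.

\bibitem[BGHSV06]{BGHSV06} E.~Ben-Sasson, O.~Goldreich, P.~Harsha, M.~Sudan and S.~Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. \emph{SIAM J.~Comput.}, 2006.

\bibitem[BHLM09]{BHLM09} E.~Ben-Sasson, P.~Harsha, O.~Lachish and A.~Matsliah. Sound 3-query PCPPs are long. \emph{ACM Trans.\ Comput.\ Theory}, 2009.

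\bibitem[BBC+26]{BBC26} A.~R.~Block, J.~Blocki, K.~Cheng, E.~Grigorescu, X.~Li, Y.~Zheng and M.~Zhu. Exponential lower bounds for 2-query relaxed locally decodable codes. arXiv:2602.20278, 2026. Preliminary version in \emph{CCC}, 2023.

\bibitem[BDG19]{BDG19} J.~Bri\"et, Z.~Dvir and S.~Gopi. Outlaw distributions and locally decodable codes. \emph{Theory of Computing}, 2019.

\bibitem[CLM26]{CLM26} K.~Cheng, X.~Li and S.~Mao. When relaxation does not help: RLDCs with small soundness yield LDCs. arXiv:2603.03717, 2026.

\bibitem[Efr12]{Efr12} K.~Efremenko. 3-query locally decodable codes of subexponential length. \emph{SIAM J.~Comput.}, 2012.

\bibitem[GGS26]{GGS26} G.~Goldberg, T.~Gur and S.~Saraogi. Lower bounds for adaptive relaxed locally decodable codes via the capped Horvitz--Thompson estimator. arXiv:2611.04678, 2026.

\bibitem[GGK19]{GGK19} O.~Goldreich, T.~Gur and I.~Komargodski. Strong locally testable codes with relaxed local decoders. \emph{ACM Trans.\ Comput.\ Theory}, 2019.

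\bibitem[GKMM25]{GKMM25} E.~Grigorescu, V.~M.~Kumar, P.~Manohar and G.~Mon. Relaxed vs.\ full local decodability with few queries: equivalence and separations for linear codes. arXiv:2511.02633, 2025.

\bibitem[GL21]{GL21} T.~Gur and O.~Lachish. On the power of relaxed local decoding algorithms. \emph{SIAM J.~Comput.}, 2021.

\bibitem[GMWZ25]{GMWZ25} T.~Gur, D.~Minzer, G.~Weissenberg and K.~Z.~Zheng. 3-query RLDCs are strictly stronger than 3-query LDCs. arXiv:2512.12960, 2025.

\bibitem[GLST98]{GLST98} V.~Guruswami, D.~Lewin, M.~Sudan and L.~Trevisan. A tight characterization of NP with 3 query PCPs. \emph{FOCS}, 1998.

\bibitem[H{\aa}s01]{Has01} J.~H{\aa}stad. Some optimal inapproximability results. \emph{J.~ACM}, 2001.

\bibitem[KT00]{KT00} J.~Katz and L.~Trevisan. On the efficiency of local decoding procedures for error-correcting codes. \emph{STOC}, 2000.

\bibitem[KdW04]{KdW04} I.~Kerenidis and R.~de~Wolf. Exponential lower bound for 2-query locally decodable codes via a quantum argument. \emph{J.~Comput.\ Syst.\ Sci.}, 2004.

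\bibitem[Kho01]{Kho01} S.~Khot. Improved inapproximability results for MaxClique, chromatic number and approximate graph coloring. \emph{FOCS}, 2001.

\bibitem[Raz98]{Raz98} R.~Raz. A parallel repetition theorem. \emph{SIAM J.~Comput.}, 1998.

\bibitem[ST00]{ST00} A.~Samorodnitsky and L.~Trevisan. A PCP characterization of NP with optimal amortized query complexity. \emph{STOC}, 2000.

\bibitem[Yek08]{Yek08} S.~Yekhanin. Towards 3-query locally decodable codes of subexponential length. \emph{J.~ACM}, 2008.

\end{thebibliography}

\end{document}
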